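\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Db}{\mathrm{D}^{b}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
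\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Resolutions of spherical orbit closures]{Resolutions of spherical orbit closures by homogeneous vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every rational homogeneous variety $\mathbf G/\mathbf P$ in characteristic zero we construct a family of homogeneous vector bundles, one for each Schubert cell. We prove that the normalization of any orbit closure of any spherical subgroup has a resolution by direct sums of these bundles whose length equals the codimension, and that it has rational singularities. This gives resolutions of Lascoux type for all Schubert varieties and for the corresponding degeneracy loci in all Dynkin types. The bundles are the projective objects of a graded highest weight category whose standard objects are the boundary ideal sheaves of Schubert varieties.
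\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Beilinson~\cite{Be}, every coherent sheaf on $\PP^n$ is represented by a complex built from the $n+1$ vector bundles $\Omega^k(k)$. Kapranov~\cite{Ka} found similar families of bundles on quadrics and on flag varieties of type $A$. These results led to the following expectation.

\begin{conjecture}\label{conjecture}
In characteristic zero, every rational homogeneous variety $\bG/\bP$ has a full exceptional collection consisting of equivariant vector bundles.
\end{conjecture}

For the classical groups, Kuznetsov and Polishchuk~\cite{KP} produced exceptional collections of the expected length. Guseva and Novikov~\cite{GN} showed that in type $C$ these collections are full and consist of vector bundles. Samokhin and van der Kallen~\cite{SvdK} constructed full exceptional collections of equivariant complexes in all types.

The results of~\cite{Be,Ka,GN} rest on exact sequences of homogeneous bundles: resolutions of the diagonal in the first two cases, and staircase complexes in the third. Such sequences carry more information than a set of generators of the derived category. Generators express a given sheaf as a complex, but this complex is usually not a resolution, and its length is hard to control.

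The first sheaves one would like to resolve are the structure sheaves of Schubert varieties. For determinantal loci this was done by Lascoux~\cite{La}, and for their symmetric and skew-symmetric versions by J\'ozefiak, Pragacz and Weyman~\cite{JPW}. In type $A$, the Schubert complexes of Sam~\cite{Sa} resolve certain Cohen--Macaulay sheaves supported on arbitrary Schubert degeneracy loci. Kummini, Lakshmibai, Sastry and Seshadri~\cite{KLSS} treat further Schubert varieties in Grassmannians, and raise the problem of constructing locally free resolutions on the whole flag variety.

\subsection{The main result}
We show that one finite family of bundles resolves all Schubert varieties in $\bG/\bP$, and many other subvarieties, in the smallest possible number of steps. Recall that a closed subgroup $\bH\subset\bG$ is \emph{spherical} if it has finitely many orbits on the full flag variety $\bG/\bB$.

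\begin{theorem}\label{theo:main}
Let $X=\bG/\bP$ be a rational homogeneous variety over an algebraically closed field of characteristic zero. There are indecomposable equivariant vector bundles $\cP_w$ on $X$, one for each Schubert cell, with the following property.

Let $Y\subset X$ be the closure of an orbit of a connected spherical subgroup, let $c$ be its codimension, and let $\nu\colon\widehat Y\to Y$ be its normalization. Then there is an exact sequence
\begin{equation}\label{eq:main}
0\to\cF_c\to\cF_{c-1}\to\dots\to\cF_0\to\nu_*\cO_{\widehat Y}\to0
\end{equation}
in which each $\cF_i$ is a direct sum of bundles $\cP_w$. Moreover, $\widehat Y$ has rational singularities.
\end{theorem}

No locally free resolution can be shorter. Among the sequences~\eqref{eq:main} there is a minimal one. It is unique up to isomorphism, and it is equivariant for any reductive subgroup preserving $Y$.

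For $\bH=\bB$ the theorem resolves the structure sheaves of all Schubert varieties. For the diagonal subgroup of $\bG\times\bG$ it resolves all $\bG$-orbit closures in $\bG/\bP\times\bG/\bQ$, including the diagonal, by external tensor products. This yields universal resolutions of degeneracy loci in all Dynkin types, see Corollary~\ref{cor:degeneracy}. The theorem also applies to all symmetric subgroups. Their orbit closures can fail to be normal~\cite{BE}. Brion~\cite{Br01} proved that an orbit closure of a spherical subgroup has rational singularities if its class is multiplicity-free. The last assertion of Theorem~\ref{theo:main} removes this assumption, at the necessary cost of normalizing.

\begin{remark}
We do not prove Conjecture~\ref{conjecture}. The bundles $\cP_w$ generate $\Db(X)$ and have no higher extensions between them, but we do not claim that they are exceptional or that they can be ordered semiorthogonally. Also, unlike~\cite{La}, we do not give a closed formula for the multiplicities in~\eqref{eq:main}.
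\end{remark}

\subsection{Basic bundles}
Let $X_w$ and $X^w$, for $w\in W^{\bP}$, be the Schubert varieties and the opposite Schubert varieties of $X$. Let $\partial X_w$ be the complement of the open cell in $X_w$, and let
\[
\xi_w=\cO_{X_w}(-\partial X_w)
\]
be its ideal sheaf, considered as a sheaf on $X$.

\begin{definition}\label{def:basic}
An indecomposable vector bundle $\cE$ on $X$ is \textbf{basic} if
\[
\rH^{>0}(X^w,\cE)=0\qquad\text{and}\qquad \rH^{>0}(X_w,\cE^\vee\otimes\xi_w)=0\qquad\text{for all } w\in W^{\bP}.
\]
\end{definition}

The bundles of Theorem~\ref{theo:main} are the basic bundles. Their main properties are as follows.

\begin{theorem}\label{theo:basic}
Up to isomorphism, the basic bundles form a family $\{\cP_w\}$ indexed by $W^{\bP}$.
\begin{enumerate}
\item Each $\cP_w$ admits a $\bG$-equivariant structure, and $\bigoplus_w\cP_w$ is a tilting bundle.
\item Each $\cP_w$ has a filtration by the sheaves $\xi_v$, in which $\xi_v$ occurs $\dim\rH^0(X^v,\cP_w)$ times.
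\item An object $F\in\Db(X)$ is represented by a bounded complex of sums of basic bundles in degrees $\le0$ if and only if $\rH^{>0}(X,F\otimes^{\mathrm L}\cO_{X^v})=0$ for all $v$.
\end{enumerate}
\end{theorem}

After a grading is introduced, the $\cP_w$ become the projective objects of a highest weight category with standard objects $\xi_w$ and costandard objects $\omega_{X^w}[\dim X^w]$, see Theorem~\ref{theo:highest}. This should be compared with van der Kallen's highest weight structure on $\bB$-modules~\cite{vdK}, on which~\cite{SvdK} is based, and with the filtrations of line bundles by sheaves on Schubert varieties found by Mathieu~\cite{Ma}. Our proofs do not use these results.

\begin{example}\label{ex:projective}
Let $X=\PP(V)=\PP^n$. Bott's formula shows that the bundles $\Omega^k(k)$, $0\le k\le n$, are basic, so there are no others. For a linear subspace $\PP(U)$ of dimension $m=n-c<n$, the sequence~\eqref{eq:main} is the Eagon--Northcott complex
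\[
0\to S^{c-1}U\otimes\Omega^n(n)\to\dots\to U\otimes\Omega^{m+2}(m+2)\to\Omega^{m+1}(m+1)\to\cO\to\cO_{\PP(U)}\to0 .
\]
For a smooth quadric $Y$, which is an orbit of $\mathrm{SO}(V)$ when $n\ge2$, it is
\[
0\to V\otimes\cO(-1)\to\cO\oplus\Omega^{n-1}(n-1)\to\cO_Y\to0 .
\]
\end{example}

\begin{example}
On the flag variety of $\mathrm{SL}_3$ there are six basic bundles. They are the line bundles $\cO$, $\cO(-1,0)$, $\cO(0,-1)$, $\cO(-1,-1)$ and the pullbacks of $\Omega^1(1)$ from the two projective planes.
\end{example}

\subsection{Sketch of the proof of Theorem~\ref{theo:main}}
We call a complex \emph{connective} if it satisfies the vanishing condition of Theorem~\ref{theo:basic}(3). This condition refers to the Schubert varieties of one Borel subgroup. Our starting point is that it does not depend on that subgroup, see Theorem~\ref{theo:change}.

To construct the basic bundles we fix a regular one-parameter subgroup and remove the higher cohomology of a complex by successive cones, one weight at a time. This is a version of the method of universal extensions~\cite{Ri,HP}, and there is no a priori reason for it to stop. However, it can be run for two opposite Borel subgroups. In one case the weights stay bounded below, and in the other they stay bounded above. Comparing the two procedures shows that finitely many steps suffice, see Proposition~\ref{prop:approx}.

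By Theorem~\ref{theo:basic}, every object of $\Db(X)$ is represented by a unique minimal complex of sums of basic bundles. The next theorem determines the ends of this complex for a subvariety. Let $Z_w\to X_w$ be a Bott--Samelson resolution. For a morphism $f\colon\widetilde Y\to X$ from a smooth projective variety and a general element $g\in\bG$, put
\[
V_w(f)=\widetilde Y\times_X gZ_w .
\]
We call these schemes the \emph{general Schubert sections} of $f$. By Kleiman's theorem~\cite{Kl} they are smooth and projective, though possibly empty or disconnected.

\begin{theorem}\label{theo:amplitude}
Let $f\colon\widetilde Y\to X$ be a morphism from an irreducible smooth projective variety, generically finite onto a subvariety of codimension $c$. Let $e$ be the largest integer such that $\rH^e(V_w(f),\cO)\ne0$ for some $w$. Then the minimal complex of $\mathrm Rf_*\cO_{\widetilde Y}$ starts in degree $-c$ and ends in degree $e$.
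\end{theorem}

The vanishing theorem behind the lower bound is of the kind used by Brion~\cite{Br02} to prove the alternation of signs in the Grothendieck group of $X$. The last ingredient is geometric.

\begin{proposition}\label{prop:unirational}
Let $f\colon\widetilde Y\to\bG/\bB$ be a resolution of an orbit closure of a connected spherical subgroup. Then all components of all general Schubert sections of $f$ are unirational.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $f\colon\widetilde Y\to Y$ be a projective resolution and put $F=\mathrm Rf_*\cO_{\widetilde Y}$. Let $\pi\colon\bG/\bB\to X$ be the projection. The variety $\pi^{-1}(Y)$ is irreducible and stable under the spherical subgroup, so it is an orbit closure. The base change $f'$ of $f$ is a resolution of it, and $\mathrm Rf'_*\cO\simeq\pi^*F$.

On a smooth projective unirational variety the structure sheaf has no higher cohomology. Hence Proposition~\ref{prop:unirational} and Theorem~\ref{theo:amplitude} show that $\pi^*F$ is connective. By Lemma~\ref{lemma:projections}, so is $F\simeq\mathrm R\pi_*\pi^*F$. By Theorems~\ref{theo:basic}(3) and~\ref{theo:amplitude}, the minimal complex of $F$ lies in degrees $[-c,0]$.

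Since $F$ has no cohomology sheaves in negative degrees, this complex is a resolution of $\mathrm R^0f_*\cO_{\widetilde Y}=\nu_*\cO_{\widehat Y}$, and $\mathrm R^{>0}f_*\cO_{\widetilde Y}=0$. As $\nu$ is finite, the last equality says that $\widehat Y$ has rational singularities.
\end{proof}

\subsection{Organization of the paper}
Section~\ref{section:preliminaries} recalls the facts we need about Schubert varieties, tilting bundles and weights. In Section~\ref{section:connective} we prove that connectivity is independent of the Borel subgroup. In Section~\ref{section:filtrations} we filter equivariant complexes by the sheaves $\xi_w$. The basic bundles are constructed in Section~\ref{section:basic}, which contains the proof of Theorem~\ref{theo:basic}. Theorem~\ref{theo:amplitude} is proved in Section~\ref{section:length}. In Section~\ref{section:spherical} we prove Proposition~\ref{prop:unirational} and give two corollaries of the main theorem.

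\subsection{Notation}
\begin{itemize}
\item $\Bbbk$, an algebraically closed field of characteristic zero;
\item $\bG$, a simply connected semisimple group over $\Bbbk$;
\item $\bB$ and $\bB^-$, opposite Borel subgroups, and $\bT=\bB\cap\bB^-$;
\item $X=\bG/\bP$, where $\bP\supset\bB$ is a parabolic subgroup;
\item $x_w$, $w\in W^{\bP}$, the $\bT$-fixed points of $X$, and $\le$, the Bruhat order;
\item $C_w=\bB x_w$ and $C^w=\bB^-x_w$, the cells with closures $X_w$ and $X^w$;
\item $\gamma\colon\Gm\to\bT$, a cocharacter that is positive on all roots of $\bB$.
\end{itemize}
From now on all pullbacks, pushforwards, tensor products and duals are derived.

\section{Preliminaries}\label{section:preliminaries}

\subsection{Schubert varieties}
The following facts are standard. See~\cite[Chapters 2 and 3]{BK} and~\cite{Br05} for (1)--(4), and~\cite[Appendix]{KL} for (5).

\begin{proposition}\label{prop:schubert}
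\leavevmode
\begin{enumerate}
\item Each $X_w$ is normal and has rational singularities. The Bott--Samelson resolution $\sigma\colon Z_w\to X_w$ is $\bB$-equivariant and is an isomorphism over $C_w$, and $\gamma$ has finitely many fixed points on $Z_w$. We have $\sigma_*\cO_{Z_w}\simeq\cO_{X_w}$ and $\sigma_*\omega_{Z_w}\simeq\omega_{X_w}$.
\item Scheme-theoretic intersections of reduced unions of the varieties $X_w$ are reduced.
\item Images and preimages of Schubert varieties under a projection $\pi\colon\bG/\bP\to\bG/\bQ$ are Schubert varieties, and $\pi_*\cO_{X_w}\simeq\cO_{\pi(X_w)}$.
\item On $\bG/\bB$ there is an ample line bundle $\cL$ such that $\xi_w\simeq\omega_{X_w}\otimes\cL$ for all $w$.
\item The point $x_v$ has an open neighborhood that is $\bT$-equivariantly isomorphic to $C_v\times C^v$ in such a way that each $\bB$-stable closed subvariety $Y$ corresponds to $C_v\times(Y\cap C^v)$.
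\end{enumerate}
\end{proposition}

By (2) and the Mayer--Vietoris sequences, we have
\begin{equation}\label{eq:boundary}
\cO_{\partial X_w}\in\langle\cO_{X_u}\mid u<w\rangle ,
\end{equation}
where the brackets denote the generated triangulated subcategory. This also holds equivariantly, with the natural linearizations. Since the cells are affine spaces, d\'evissage shows that the sheaves $\cO_{X^v}$ generate $\Db(X)$ as a thick subcategory. Hence so do their duals
\[
\cN_v=(\cO_{X^v})^\vee .
\]
For $F\in\Db(X)$ we put
\[
\Gamma_v(F)=\RG(X,F\otimes\cO_{X^v})=\RHom(\cN_v,F).
\]

\subsection{Tilting bundles and minimal complexes}\label{subsection:tilting}
A vector bundle $\cE$ on $X$ is \textbf{tilting} if $\Ext^{>0}(\cE,\cE)=0$ and $\cE$ generates $\Db(X)$ as a thick subcategory. In this case the algebra $\End(\cE)$ has finite global dimension, and $\RHom(\cE,-)$ identifies $\Db(X)$ with the bounded derived category of its finite-dimensional modules~\cite{Bo}. The indecomposable summands of $\cE$ correspond to the indecomposable projective modules. In particular, their classes form a basis of $K_0(X)\simeq\ZZ^{W^{\bP}}$.

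Every $F\in\Db(X)$ is then represented by a bounded complex of sums of these summands whose differentials lie in the radical. This \textbf{minimal complex} is unique up to isomorphism. It lies in degrees $\le e$ if and only if $\Ext^{>e}(\cE,F)=0$. It lies in degrees $\ge-c$ if and only if $\Ext^{>c}(F,\cE)=0$.

\subsection{Weights}
Let $\cD$ be the bounded derived category of coherent sheaves on $X$ that are equivariant for the action of $\Gm$ through $\gamma$. It is Hom-finite and idempotent complete, and $\Hom_{\cD}$ is the weight zero part of $\Hom$. For a graded complex of vector spaces $M$ we denote by $M_j$ its part of weight $j$. We denote by $F\langle j\rangle$ the twist of $F$ by the character of weight $j$.

The fixed points of $\gamma$ are the $x_v$. Let $F|_v$ be the derived fiber of $F\in\cD$ at $x_v$. The \textbf{weights of $F$} are the weights occurring in the complexes $F|_v$. A nonzero object has at least one weight, because its support contains a fixed point.

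The coordinate functions on $C^v$ have positive weights, and those on $C_v$ have negative weights. Replacing $(\bB,\gamma)$ by $(\bB^-,\gamma^{-1})$ exchanges the $X_v$ with the $X^v$, reverses the Bruhat order and changes the signs of all weights. We call the result of this replacement the \emph{opposite} of a statement.

\begin{lemma}\label{lemma:weights}
The weights of $\xi_w$ and of $\cN_w$ are nonnegative. Moreover,
\[
(\xi_w|_v)_0=\begin{cases}\Bbbk,&v=w,\\0,&v\ne w,\end{cases}
\qquad\qquad
(\cN_w|_v)_0=\begin{cases}\Bbbk,&v\ge w,\\0,&v\not\ge w.\end{cases}
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:schubert}(5), the fibers of $\cO_{X_w}$ and $\xi_w$ at $x_v$ are computed by the minimal free resolutions of their restrictions to $C^v$. These restrictions are modules over a positively graded polynomial ring. The first is a nonzero quotient of this ring if $v\le w$, and is zero otherwise. The second is $\Bbbk$ if $v=w$, and is concentrated in positive weights otherwise. This proves the assertions about $\xi_w$. It also shows that $\cO_{X_w}$ has nonnegative weights, and that $(\cO_{X_w}|_v)_0$ is $\Bbbk$ for $v\le w$ and zero otherwise. Passing to the opposite statement and dualizing gives the assertions about $\cN_w$.
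\end{proof}

The next lemma is an instance of the weight estimates for local cohomology used by Teleman~\cite{Te} and Halpern-Leistner~\cite{HL}.

\begin{lemma}\label{lemma:leading}
Let $F\in\cD$.
\begin{enumerate}
\item If all weights of $F$ are $\ge a$, then the restriction map $\Gamma_v(F)\to F|_v$ is a quasi-isomorphism in weights $\le a$.
\item If all weights of $F$ are $\le b$, then the restriction map $\RG(X,F\otimes\cO_{X_v})\to F|_v$ is a quasi-isomorphism in weights $\ge b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second statement is opposite to the first. For the first, let $\sigma\colon Z\to X^v\subset X$ be a Bott--Samelson resolution, so that $\Gamma_v(F)=\RG(Z,\sigma^*F)$. Consider the Bia\l ynicki-Birula cells
\[
S_z=\{y\in Z\mid\textstyle\lim_{t\to\infty}\gamma(t)y=z\},
\]
where $z$ runs over the fixed points. They are the successive differences of a filtration of $Z$ by closed subsets, and the open cell is $C^v$. Each $S_z$ is an affine space with coordinates of positive weights, and the weights of its normal bundle $N$ at $z$ are positive.

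Let $S_z$ have codimension $d>0$. The local cohomology of $\sigma^*F$ along $S_z$ has an exhaustive increasing filtration with factors
\[
\RG(S_z,\ \sigma^*F|_{S_z}\otimes S^nN\otimes\det N)[-d],\qquad n\ge0 .
\]
Taking minimal free resolutions on $S_z$, we see that these factors have weights $>a$. So in weights $\le a$ the complex $\Gamma_v(F)$ agrees with $\RG(C^v,F|_{C^v})$. Finally, $F|_{C^v}$ is a complex of graded free modules generated in weights $\ge a$, so it agrees with $F|_v$ in weights $\le a$.
\end{proof}

\begin{corollary}\label{cor:weights}
The weights of $\RG(X,F)$ lie between the least and the greatest weight of $F$. In particular, $\Ext^\bullet_{\cD}(F,F')=0$ if all weights of $F'$ are greater than all weights of $F$, or if all of them are smaller.
\end{corollary}

\begin{proof}
The variety $X$ is both a Schubert variety and an opposite Schubert variety, so both parts of Lemma~\ref{lemma:leading} apply. For the second claim consider $F^\vee\otimes F'$.
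\end{proof}

We also recover the well-known duality between the two bases of Schubert sheaves~\cite{BL,Br02}.

\begin{corollary}\label{cor:duality}
We have $\Gamma_w(\xi_w)=\Bbbk$, in degree and weight zero, and $\Gamma_v(\xi_w)=0$ for $v\ne w$. The complex $\Gamma_v(\cN_w)$ has nonnegative weights, and its weight zero part is $\Bbbk$ for $v\ge w$ and vanishes otherwise.
\end{corollary}

\begin{proof}
Lemmas~\ref{lemma:weights} and~\ref{lemma:leading}(1) compute both complexes in weights $\le0$. The weights of $\cO_{X^v}$ are nonpositive, so by Lemma~\ref{lemma:leading}(2) no complex $\Gamma_v(\cO_{X_u})$ has a positive weight. By~\eqref{eq:boundary} the same holds for $\Gamma_v(\xi_w)$.
\end{proof}

\section{Connective complexes}\label{section:connective}

In this section we show that the vanishing of higher cohomology on the Schubert varieties of one Borel subgroup implies the same vanishing for every Borel subgroup.

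\begin{definition}
An object $F\in\Db(X)$ is \textbf{connective} if $\rH^{>0}(\Gamma_v(F))=0$ for all $v\in W^{\bP}$. We denote by $\cA\subset\Db(X)$ the class of connective objects, and put
\[
\cC=\{C\in\Db(X)\mid\Ext^{>0}(C,F)=0\text{ for all }F\in\cA\}.
\]
\end{definition}

Both classes are closed under extensions and direct summands. Also $\cA[1]\subset\cA$ and $\cC[-1]\subset\cC$. We say that an object of $\cD$ lies in $\cA$ or $\cC$ if it does so after forgetting the equivariant structure.

\begin{theorem}\label{theo:change}
The class $\cA$ is stable under translation by every element of $\bG$.
\end{theorem}

\begin{proof}
The group $\bG$ is generated by the minimal parabolic subgroups $\bQ\supsetneq\bB^-$. So it is enough to fix such a subgroup, an object $F\in\cA$ and a variety $Y=X^v$, and to prove that
\begin{equation}\label{eq:change}
\rH^{>0}(X,F\otimes\cO_{qY})=0\qquad\text{for all }q\in\bQ .
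\end{equation}
This is clear if $Y$ is $\bQ$-stable. Otherwise consider the diagram
\[
\PP^1=\bQ/\bB^-\xleftarrow{\ p\ }\bQ\times^{\bB^-}Y\xrightarrow{\ m\ }X .
\]
The map $m$ is birational onto an opposite Schubert variety $X^u$. Its source and its image have rational singularities, so $m_*\cO\simeq\cO_{X^u}$. Put $K=p_*m^*F\in\Db(\PP^1)$. Then $\RG(\PP^1,K)=\Gamma_u(F)$. Since $p$ is flat, the derived fiber of $K$ at $q\bB^-$ is $\RG(X,F\otimes\cO_{qY})$.

The fiber of $K$ at the base point is $\Gamma_v(F)$, which lies in degrees $\le0$. By Nakayama's lemma, the sheaves $\cH^i(K)$ with $i>0$ vanish near this point, so they have finite support. On a smooth curve every complex is the sum of its shifted cohomology sheaves. Therefore
\[
\rH^0(\PP^1,\cH^i(K))\subset\rH^i(\PP^1,K)=\rH^i(\Gamma_u(F))=0\qquad\text{for }i>0 .
\]
Thus $\cH^i(K)=0$ for $i>0$. All derived fibers of $K$ then lie in degrees $\le0$, which is~\eqref{eq:change}.
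\end{proof}

\begin{corollary}\label{cor:connective}
\leavevmode
\begin{enumerate}
\item Fix any $g\in\bG$. Then $F\in\cA$ if and only if $\rH^{>0}(X,F\otimes\cO_{gX_w})=0$ for all $w$. In particular, $\cA$ and $\cC$ do not change when $\bB$ and $\bB^-$ are exchanged.
\item A connective complex has no cohomology sheaves in positive degrees.
\item Every object of $\cA\cap\cC$ is a vector bundle.
\end{enumerate}
\end{corollary}

\begin{proof}
The family $\{gX_w\}$ is a translate of the family $\{X^v\}$, which gives (1). One of the $X_w$ is a point, so by (1) all derived fibers of a connective complex lie in degrees $\le0$. This gives (2). Skyscraper sheaves are connective, so all derived fibers of an object of $\cC$ lie in degrees $\ge0$. Together these give (3).
\end{proof}

\begin{lemma}\label{lemma:projections}
For a projection $\pi\colon\bG/\bP\to\bG/\bQ$, the functors $\pi^*$ and $\pi_*$ preserve connective complexes.
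\end{lemma}

\begin{proof}
Apply the projection formula and Proposition~\ref{prop:schubert}(3).
\end{proof}

\section{Schubert filtrations}\label{section:filtrations}

In the Grothendieck group, Corollary~\ref{cor:duality} says that $\Gamma_w(F)$ is the coefficient of $\xi_w$ in the class of $F$. For equivariant complexes this expansion comes from a filtration.

\begin{lemma}\label{lemma:peeling}
Let $a$ be the least weight of a nonzero object $F\in\cD$, and let $w$ be minimal among the elements with $M=(F|_w)_a\ne0$. Then there is a morphism $F\to M\otimes\xi_w$ in $\cD$ that induces an isomorphism $\Gamma_w(F)_a\to\Gamma_w(M\otimes\xi_w)=M$.
\end{lemma}

\begin{proof}
The weights of $F^\vee$ are $\le-a$. By Lemma~\ref{lemma:leading}(2),
\[
\RG(X,F^\vee\otimes\cO_{X_u})_{-a}\simeq(F^\vee|_u)_{-a}\qquad\text{for all }u .
\]
This is zero for $u<w$ and is $M^\vee$ for $u=w$. By~\eqref{eq:boundary}, restriction to $x_w$ gives an isomorphism $\RHom(F,\xi_w)_{-a}\simeq M^\vee$. The identity of $M$ therefore defines a morphism $F\to M\otimes\xi_w$ that is the identity on the weight $a$ parts of the fibers at $x_w$. Both objects have weights $\ge a$, so the claim follows from Lemma~\ref{lemma:leading}(1).
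\end{proof}

\begin{proposition}\label{prop:filtration}
Every $F\in\cD$ is a finite iterated extension of the objects $\Gamma_w(F)_j\otimes\xi_w$, each taken once, where $w\in W^{\bP}$ and $j\in\ZZ$. For every integer $n$ there is a distinguished triangle
\[
F_{>n}\to F\to F_{\le n}
\]
such that all weights of $F_{>n}$ are $>n$, and $\Gamma_v(F_{\le n})=\bigoplus_{j\le n}\Gamma_v(F)_j$ for all $v$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:leading}(1), the least weight of a nonzero object $F$ equals the least weight of $\bigoplus_v\Gamma_v(F)$. In particular, $F=0$ if all $\Gamma_v(F)$ vanish.

If $F\ne0$, complete the morphism of Lemma~\ref{lemma:peeling} to a triangle $F'\to F\to M\otimes\xi_w$. By Corollary~\ref{cor:duality}, the complex $\bigoplus_v\Gamma_v(F')$ is obtained from $\bigoplus_v\Gamma_v(F)$ by deleting the summand $\Gamma_w(F)_a$. Repeating this step, we reach zero after finitely many steps, and the summands are deleted in order of increasing weight. We take for $F_{>n}$ the object obtained when all summands of weight $\le n$ have been deleted.
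\end{proof}

\begin{corollary}\label{cor:filtration}
A connective $\Gm$-equivariant vector bundle $\cE$ has a filtration by subsheaves whose factors are twists of the $\xi_v$. The factor $\xi_v\langle j\rangle$ occurs $\dim\rH^0(X^v,\cE)_j$ times.
\end{corollary}

\begin{proof}
All complexes $\Gamma_v(\cE)=\RG(X^v,\cE)$ are concentrated in degree zero.
\end{proof}

\section{Construction of the basic bundles}\label{section:basic}

\subsection{Approximations}
The following proposition is the central step of the paper.

\begin{proposition}\label{prop:approx}
Let $C\in\cD$ be an object of $\cC$ with weights in an interval $[a,b]$. Then there is a distinguished triangle
\[
C\to\cE\to C'
\]
in $\cD$ with $\cE\in\cA\cap\cC$ and $C'\in\cC$. If $\rH^{>0}(\Gamma_v(C))_a=0$ for all $v$, it can be chosen so that all weights of $C'$ are $>a$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing higher cohomology in weights $\le b$.}
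Suppose $F\in\cD$ has weights $\ge a$. For an integer $j\ge a$ and $v\in W^{\bP}$ put
\[
M=\bigoplus_{i>0}\rH^i(\Gamma_v(F))_j[-i],
\]
and let $F'$ be the cone of the evaluation morphism $M\otimes\cN_v\to F$. The cone of $F\to F'$ is $M[1]\otimes\cN_v$. It lies in $\cC$, because $\cN_v\in\cC$ and $M[1]$ lies in degrees $\ge0$. Its weights are $\ge j$ by Lemma~\ref{lemma:weights}. By Corollary~\ref{cor:duality}, we have $\rH^{>0}(\Gamma_v(F'))_j=0$, while
\[
\Gamma_u(F')_{j'}=\Gamma_u(F)_{j'}\qquad\text{if }j'<j,\text{ or if }j'=j\text{ and }u\not\ge v .
\]
Fix a total order refining the Bruhat order. Starting from $C$, perform this operation for all pairs $(j,v)$ with $a\le j\le b$, in lexicographic order. The result is a triangle
\[
C\xrightarrow{\ i^+\ }F^+\to C^+ .
\]
Here $C^+$ and $F^+$ lie in $\cC$ and have weights $\ge a$, and all the groups $\rH^{>0}(\Gamma_v(F^+))$ are concentrated in weights $>b$. Under the last hypothesis of the proposition, the operations with $j=a$ are trivial, so the weights of $C^+$ are $>a$.

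Proposition~\ref{prop:filtration} with $n=b$ now gives a triangle
\[
R^+\to F^+\to A^+
\]
in which $A^+$ is connective and all weights of $R^+$ are $>b$.

\emph{Step 2: the opposite construction.}
By Corollary~\ref{cor:connective}(1), the opposite of Step~1 involves the same classes $\cA$ and $\cC$. It gives triangles
\[
C\xrightarrow{\ i^-\ }F^-\to C^-\qquad\text{and}\qquad R^-\to F^-\to A^- ,
\]
where $C^-\in\cC$ and $A^-\in\cA$, the weights of $F^-$ are $\le b$, and the weights of $R^-$ are $<a$.

\emph{Step 3: comparison.}
Since $\Ext^1(C^-,A^+)=0$, the composition $C\to F^+\to A^+$ extends along $i^-$ to a morphism $F^-\to A^+$ in $\cD$. Corollary~\ref{cor:weights} gives
\[
\Ext^\bullet_{\cD}(F^-,R^+)=0\qquad\text{and}\qquad\Ext^\bullet_{\cD}(C,R^+)=0 .
\]
By the first equality this morphism lifts to $\alpha\colon F^-\to F^+$. By the second, $\alpha\circ i^-=i^+$. In the same way we obtain $\beta\colon F^+\to F^-$ with $\beta\circ i^+=i^-$.

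The element $\varphi=\alpha\circ\beta$ of the finite-dimensional algebra $\End_{\cD}(F^+)$ satisfies $\varphi\circ i^+=i^+$. Let $\epsilon$ be its spectral idempotent for the eigenvalue $1$. We can write $\epsilon=p(\varphi)$ for a polynomial $p$ with $p(0)=0$ and $p(1)=1$. Then $\epsilon$ factors through $F^-$, and $\epsilon\circ i^+=i^+$.

Let $\cE$ be the image of $\epsilon$. It is a direct summand of both $F^+$ and $F^-$. As a summand of $F^+$, it lies in $\cC$, and the groups $\rH^{>0}(\Gamma_v(\cE))$ are concentrated in weights $>b$. As a summand of $F^-$, it has weights $\le b$. Then $\cE\otimes\cO_{X^v}$ also has weights $\le b$, and so does $\Gamma_v(\cE)$ by Corollary~\ref{cor:weights}. We conclude that $\rH^{>0}(\Gamma_v(\cE))=0$ for all $v$, that is, $\cE\in\cA$.

Finally, $i^+$ factors through $\cE$. The cone $C'$ of $C\to\cE$ is therefore a direct summand of $C^+$, and so it has the required properties.
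\end{proof}

\begin{proposition}\label{prop:tilting}
There is a $\Gm$-equivariant tilting bundle $\cE\in\cA\cap\cC$ such that
\[
\cA=\{F\in\Db(X)\mid\Ext^{>0}(\cE,F)=0\}.
\]
\end{proposition}

\begin{proof}
Fix $v$ and put $C_0=\cN_v$. Repeated use of Proposition~\ref{prop:approx} gives triangles $C_i\to\cE_i\to C_{i+1}$ with $\cE_i\in\cA\cap\cC$ and $C_i\in\cC$. Choose $m\ge1$ such that $\cN_v[m-1]$ is connective. Then the composition $C_m[-m]\to\cN_v$ of the connecting morphisms is zero. Hence $\cN_v$ is a direct summand of its cone, which is an iterated extension of the objects $\cE_i[-i]$ with $0\le i<m$.

Let $\cE$ be the sum of all these $\cE_i$ over all $v$. It lies in $\cA\cap\cC$. So $\Ext^{>0}(\cE,\cE)=0$, and $\cE$ is a vector bundle by Corollary~\ref{cor:connective}(3). It generates $\Db(X)$, because the $\cN_v$ do. If $F\in\cA$, then $\Ext^{>0}(\cE,F)=0$ since $\cE\in\cC$. Conversely, if $\Ext^{>0}(\cE,F)=0$, then the description of $\cN_v$ above gives $\Ext^{>0}(\cN_v,F)=0$ for all $v$.
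\end{proof}

\begin{corollary}\label{cor:criterion}
An object $C$ lies in $\cC$ if and only if $\Ext^{>0}(C,\xi_w)=0$ for all $w$. The basic bundles are exactly the indecomposable objects of $\cA\cap\cC$, and these are exactly the indecomposable summands of $\cE$.
\end{corollary}

\begin{proof}
The condition is necessary, because $\xi_w\in\cA$ by Corollary~\ref{cor:duality}. If it holds, then $\Ext^{>0}(C,\cE)=0$ by Corollary~\ref{cor:filtration}. So the minimal complex of $C$ lies in degrees $\ge0$, while the minimal complexes of connective objects lie in degrees $\le0$. Hence $C\in\cC$. Thus the two conditions of Definition~\ref{def:basic} express membership in $\cA$ and in $\cC$. An object lies in both classes if and only if its minimal complex is concentrated in degree zero.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:basic}}\label{subsection:proof-basic}
By Corollary~\ref{cor:criterion} and Subsection~\ref{subsection:tilting}, there are exactly $|W^{\bP}|$ basic bundles, and their sum is tilting. Part (3) follows from Proposition~\ref{prop:tilting}.

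Next we label the basic bundles. By Corollary~\ref{cor:duality}, the object $\cN_w$ satisfies the last hypothesis of Proposition~\ref{prop:approx} with $a=0$. So there is a morphism from $\cN_w$ to an equivariant bundle $\cE'\in\cA\cap\cC$ whose cone has positive weights. Then
\[
\Hom_{\cD}(\cN_w,\cE')=\rH^0(\Gamma_w(\cE'))_0=\Bbbk .
\]
Hence this morphism factors through a single summand in a decomposition of $\cE'$ into indecomposable objects of $\cD$. Denote this summand by $\cP_w$. We obtain a triangle
\begin{equation}\label{eq:label}
\cN_w\to\cP_w\to C'_w
\end{equation}
in which all weights of $C'_w$ are positive. By Lemma~\ref{lemma:weights}, the least weight of $\cP_w$ is zero, and it occurs exactly at the points $x_v$ with $v\ge w$. So the $\cP_w$ are pairwise non-isomorphic in $\cD$, even up to twist.

The $\cP_w$ correspond to graded modules over the finite-dimensional graded algebra $\End(\cE)$. Over such an algebra, an indecomposable graded module stays indecomposable when the grading is forgotten, and its grading is unique up to shift~\cite{GG}. Thus the $\cP_w$ are pairwise non-isomorphic basic bundles. By counting, every basic bundle is one of them. Part (2) now follows from Corollary~\ref{cor:filtration}.

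It remains to construct equivariant structures. For $g\in\bG$ the bundle $g^*\cP_w$ is basic by Theorem~\ref{theo:change}. Since $\bG$ is connected, it has the same class in $K_0(X)$ as $\cP_w$, so it is isomorphic to $\cP_w$. Hence the pairs consisting of an element $g\in\bG$ and an isomorphism $g^*\cP_w\simeq\cP_w$ form a linear algebraic group that surjects onto $\bG$. By Levi's theorem this surjection splits on Lie algebras, and the splitting integrates because $\bG$ is semisimple and simply connected. This gives the required action of $\bG$ on $\cP_w$.\qed

\begin{corollary}\label{cor:functorial}
The pullback of a basic bundle along $\bG/\bP\to\bG/\bQ$ is basic. The basic bundles on a product of two flag varieties are the external tensor products of basic bundles.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemma:projections} and adjunction, the pullback functor preserves both $\cA$ and $\cC$. It is fully faithful, so it preserves indecomposability. External products of basic bundles satisfy the conditions of Definition~\ref{def:basic} by the K\"unneth formula. Their endomorphism algebras are local, and their classes form a basis of the Grothendieck group of the product. So they are all the basic bundles.
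\end{proof}

\begin{remark}\label{rem:equivariant}
Let $F$ be a connective sheaf that is equivariant for a reductive subgroup $\bH\subset\bG$. Then its minimal complex can be made $\bH$-equivariant, with terms $\bigoplus_wM_{i,w}\otimes\cP_w$ for some representations $M_{i,w}$ of $\bH$. Indeed, this complex is obtained by taking successive projective covers. By complete reducibility, the generators at each step can be lifted equivariantly.
\end{remark}

\subsection{The highest weight structure}
Consider the graded algebra $\Lambda=\End(\bigoplus_w\cP_w)$, with the linearizations fixed in~\eqref{eq:label}. Finite-dimensional graded $\Lambda$-modules form the heart $\cH$ of a $t$-structure on $\cD$. Let $L_w\in\cH$ be the simple quotient of $\cP_w$, and put $\nabla_w=\omega_{X^w}[\dim X^w]$. Order the pairs $(j,w)\in\ZZ\times W^{\bP}$ lexicographically.

\begin{theorem}\label{theo:highest}
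The heart $\cH$ is a highest weight category with standard objects $\xi_w\langle j\rangle$ and costandard objects $\nabla_w\langle j\rangle$. More precisely, these objects lie in $\cH$, and the following statements hold.
\begin{enumerate}
\item There is a surjection $\cP_w\to\xi_w$ whose kernel has a finite filtration by objects $\xi_v\langle j\rangle$ with $(j,v)>(0,w)$.
\item The object $L_w$ occurs in $\xi_w$ once, and all other composition factors have the form $L_u\langle j\rangle$ with $j<0$.
\item We have $\Ext^\bullet(\xi_w,\nabla_w)=\Bbbk$, and $\Ext^\bullet(\xi_w,\nabla_v)=0$ for $v\ne w$.
\item The multiplicities satisfy the reciprocity law $(\cP_w:\xi_v\langle j\rangle)=[\nabla_v\langle j\rangle:L_w]$.
\end{enumerate}
\end{theorem}

\begin{proof}
The complex $\RHom(\cP_u,\xi_w)$ is concentrated in degree zero, because $\xi_w$ is a connective sheaf. So $\xi_w\in\cH$. Serre duality on the Cohen--Macaulay variety $X^v$ gives
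\[
\RHom(F,\nabla_v)\simeq\Gamma_v(F)^\vee .
\]
Taking $F=\xi_w$ gives (3). Taking $F=\cP_w$ shows that $\nabla_v\in\cH$, and together with Corollary~\ref{cor:filtration} it gives (4). Statement (1) follows from~\eqref{eq:label}, Lemma~\ref{lemma:peeling} and Proposition~\ref{prop:filtration}.

For (2), note that $(C'_u)^\vee$ has negative weights. By Lemma~\ref{lemma:leading}(2) and~\eqref{eq:boundary}, so does $\RHom(C'_u,\xi_w)$. Hence in nonnegative weights $\RHom(\cP_u,\xi_w)$ agrees with $\RHom(\cN_u,\xi_w)=\Gamma_u(\xi_w)$, which is computed in Corollary~\ref{cor:duality}.
\end{proof}

\section{The length of the minimal complex}\label{section:length}

In this section we prove Theorem~\ref{theo:amplitude}. Let $f\colon\widetilde Y\to X$ be as in that theorem, and put $F=f_*\cO_{\widetilde Y}$.

We use the following consequences of Kleiman's theorem~\cite{Kl}. For general $g$ the maps $f$ and $g\circ\sigma\colon Z_w\to X$ are transverse. So $V_w=V_w(f)$ is smooth of the expected dimension, the defining fiber square is Tor-independent, and
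\begin{equation}\label{eq:adjunction}
\omega_{V_w}\simeq\omega_{\widetilde Y}\otimes\omega_{Z_w}\otimes\omega_X^{-1},
\end{equation}
where pullbacks to $V_w$ are understood. Moreover, given dense open subsets of $\widetilde Y$ and $Z_w$, their fiber product is dense in $V_w$ for general $g$. In particular, the map $V_w\to X$ is generically finite onto its image on every component.

\begin{lemma}\label{lemma:KV}
Suppose $X=\bG/\bB$. Then for general $g\in\bG$ and all $w$ we have $\Ext^i(F,g_*\xi_w)=0$ for $i\ne c$.
\end{lemma}

\begin{proof}
By Grothendieck duality,
\[
\RHom(F,g_*\xi_w)\simeq\RG\big(\widetilde Y,\ \omega_{\widetilde Y}\otimes f^*(\omega_X^{-1}\otimes g_*\xi_w)\big)[-c].
\]
Proposition~\ref{prop:schubert} gives $g_*\xi_w\simeq(g\sigma)_*\omega_{Z_w}\otimes\cL$. By base change, the projection formula and~\eqref{eq:adjunction}, we get
\[
\RHom(F,g_*\xi_w)\simeq\RG(V_w,\ \omega_{V_w}\otimes\cL)[-c].
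\]
The pullback of $\cL$ is nef and big on each component of $V_w$. So the claim follows from the Kawamata--Viehweg vanishing theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:amplitude}]
For general $g$, base change gives
\[
\RG(X,F\otimes\cO_{gX_w})\simeq\RG(V_w,\cO).
\]
By Corollary~\ref{cor:connective}(1), $e$ is therefore the least integer for which $F[e]$ is connective. By Theorem~\ref{theo:basic}(3), the minimal complex of $F$ ends in degree $e$.

To show that it has no terms in degrees $<-c$, we must check that $\Ext^{>c}(F,\cP_u)=0$ for all $u$. Let $\pi\colon\bG/\bB\to X$ be the projection. The functor $\pi^*$ is fully faithful, and $\pi^*\cP_u$ is basic by Corollary~\ref{cor:functorial}. Also $\pi^*F\simeq f'_*\cO$, where the base change $f'$ of $f$ is generically finite onto a subvariety of the same codimension $c$. So we may assume that $X=\bG/\bB$. For every $g$, the bundle $\cP_u\simeq g_*\cP_u$ is filtered by the sheaves $g_*\xi_w$. Hence the required vanishing follows from Lemma~\ref{lemma:KV}.

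Finally, at the generic point of $f(\widetilde Y)$ the complex $F$ is a nonzero module of finite length over a regular local ring of dimension $c$. Its projective dimension is $c$, so the term of degree $-c$ is nonzero.
\end{proof}

\begin{remark}
In particular, let $Y\subset X$ be any subvariety with rational singularities. Then $\cO_Y$ has a finite resolution by sums of basic bundles if and only if the structure sheaves of the general Schubert sections of a desingularization of $Y$ have no higher cohomology. In that case the minimal resolution has length $\operatorname{codim}Y$.
\end{remark}

\section{Spherical orbit closures}\label{section:spherical}

\subsection{Proof of Proposition~\ref{prop:unirational}}
In this subsection $X=\bG/\bB$, the subgroup $\bH$ is connected and spherical, and $O\subset X$ is an $\bH$-orbit. For a simple reflection $s$, let $\pi_s\colon X\to\bG/\bP_s$ be the corresponding $\PP^1$-bundle. Given simple reflections $s_1,s_2,\dots$, consider the varieties of chains
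\[
O^{(n)}=\{(y_0,\dots,y_n)\in X^{n+1}\mid y_0\in O,\ \pi_{s_j}(y_{j-1})=\pi_{s_j}(y_j)\text{ for }1\le j\le n\}.
\]
Let $q_n\colon O^{(n)}\to X$ be the last projection. The variety $O^{(n)}$ is a tower of $\PP^1$-bundles over $O$, so it is irreducible. The image of $q_n$ is irreducible and $\bH$-stable. Since $\bH$ has finitely many orbits, this image contains a dense orbit $O_n$.

\begin{lemma}\label{lemma:chains}
For $y\in O_n$, every irreducible component of $q_n^{-1}(y)$ is unirational.
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=0$ the fiber is a point. Let $n>0$, put $\pi=\pi_{s_n}$ and $z=\pi(y)$, and let $\bS\subset\bH$ be the stabilizer of $z$. Forgetting the last entry of a chain identifies $q_n^{-1}(y)$ with
\[
\Phi=(\pi\circ q_{n-1})^{-1}(z).
\]
The maps $\pi\circ q_n$ and $\pi\circ q_{n-1}$ have the same image, and both $\pi(O_n)$ and $\pi(O_{n-1})$ are dense orbits in it. Hence $\pi(O_{n-1})=\bH z$.

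The preimage of $\bH z$ in $O^{(n-1)}$ is isomorphic to $\bH\times^{\bS}\Phi$. It contains $q_{n-1}^{-1}(O_{n-1})$ as a dense $\bH$-stable open subset. So this subset meets $\Phi$ in a dense subset. Choose $y'\in O_{n-1}$ with $\pi(y')=z$. Then $O_{n-1}\cap\pi^{-1}(z)=\bS y'$. It follows that the action map
\[
\bS\times q_{n-1}^{-1}(y')\to\Phi
\]
has dense image. The components of the linear algebraic group $\bS$ are rational, and the components of $q_{n-1}^{-1}(y')$ are unirational by induction. Hence the components of $\Phi$ are unirational.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unirational}]
Let $O$ be the dense orbit in $f(\widetilde Y)$, and let $Z_w$ be defined by the reduced expression $w=s_n\cdots s_1$. Then $gZ_w$ is the variety of chains $(y_0,\dots,y_n)$ with $y_n=g\bB$ and $\pi_{s_j}(y_{j-1})=\pi_{s_j}(y_j)$, and it is mapped to $X$ by $y_0$. Thus
\[
O\times_XgZ_w=q_n^{-1}(g\bB).
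\]
For general $g$ this fiber is either empty or lies over $O_n$. By Kleiman's theorem, it has a dense open subset in common with $V_w(f)$. So the claim follows from Lemma~\ref{lemma:chains}.
\end{proof}

\subsection{Two corollaries}
The first corollary extends a vanishing theorem of~\cite{Br01} beyond the multiplicity-free case.

\begin{corollary}
In the setting of Theorem~\ref{theo:main}, we have $\rH^{>0}(\widehat Y,\nu^*\mathcal M)=0$ for every globally generated line bundle $\mathcal M$ on $X$.
\end{corollary}

\begin{proof}
We have $\rH^{>0}(X_w,\mathcal M\otimes\xi_w)=0$ for all $w$, see~\cite[Proposition~1]{BL}. So $\mathcal M^{-1}\in\cC$ by Corollary~\ref{cor:criterion}. The sheaf $\nu_*\cO_{\widehat Y}$ is connective by Theorem~\ref{theo:main}, hence $\Ext^{>0}(\mathcal M^{-1},\nu_*\cO_{\widehat Y})=0$.
\end{proof}

The second corollary concerns degeneracy loci. Let $X=\bG/\bP$ and $X'=\bG/\bQ$, with basic bundles $\cP_u$ and $\cP'_v$. Let $S$ be a variety with a $\bG$-torsor and with reductions of this torsor to $\bP$ and to $\bQ$. These data amount to a $\bG$-equivariant map from the torsor to $X\times X'$. By pullback and descent, every equivariant bundle on $X\times X'$ defines a bundle on $S$. In the same way every orbit closure $Y\subset X\times X'$ defines a closed subscheme $S_Y\subset S$, the locus where the relative position of the two reductions lies in $Y$.

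\begin{corollary}\label{cor:degeneracy}
Let $Y\subset X\times X'$ be a $\bG$-orbit closure of codimension $c$. Then $\cO_Y$ has a $\bG$-equivariant resolution of length $c$ with terms
\[
\cF_i=\bigoplus_{u,v}M_{i,u,v}\otimes(\cP_u\boxtimes\cP'_v),
\]
where the $M_{i,u,v}$ are representations of $\bG$. If $S$ is Cohen--Macaulay and every component of $S_Y$ has codimension $c$, then the associated complex of vector bundles on $S$ is a resolution of $\cO_{S_Y}$.
\end{corollary}

\begin{proof}
The diagonal subgroup of $\bG\times\bG$ is spherical by the Bruhat decomposition. The variety $Y$ is a locally trivial fibration over $X'$ whose fiber is a Schubert variety, so it is normal. The first claim now follows from Theorem~\ref{theo:main}, Corollary~\ref{cor:functorial} and Remark~\ref{rem:equivariant}.

The associated complex on $S$ has length $c$, its last cokernel is $\cO_{S_Y}$, and it is exact outside $S_Y$. The depth of $\cO_S$ is at least $c$ at every point of $S_Y$. So the complex is a resolution by the acyclicity lemma of Peskine and Szpiro~\cite{PS}.
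\end{proof}

\end{document}
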